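\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\Eval}{\operatorname{Eval}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{Stretched-Exponential Lower Bounds for\\ All Combinatorial Pivot Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
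We study the simplex method for abstract objective functions on simple polytopes, that is, for orderings of the vertices with a single local minimum in every face. A pivot rule is combinatorial if it decides on the basis of the improving edges at the vertices that it has visited; it may use randomness and unlimited memory. On a $d$-polytope with $n$ facets, a monotone path of quasi-polynomial length to the optimum always exists, and the combinatorial rule \textsc{Random-Facet} makes $2^{O(\sqrt{n\log n})}$ pivots in expectation. The best lower bound that holds for all rules is $d^{\Omega(\log d)}$ (Balig\'acs, Disser, and Mosis, 2026). We show that no combinatorial pivot rule is quasi-polynomial: on an explicit simple $d$-polytope with $O(d^{6/5})$ facets, one distribution of abstract objective functions forces every such rule to make $2^{\Omega((d/\log d)^{1/5})}$ pivots. Hence the optimal worst-case expected number of pivots is $2^{n^{\Theta(1)}}$.

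The proof hides a hierarchy of absorbing regions, each of which restarts the work of the rule, and it has two ingredients. First, on a cube, an improving edge helps to hide an independent region only half of the time, which limits the known hierarchies to logarithmic depth. We replace the factors of the cube by polytopes of difference constraints on which almost every unfinished coordinate helps. Second, a rule could stop just outside a region that it has located. We surround the coordinates that define the region with decoys, and we show that the approach to the region can be replayed from a short record, so that the rule falls in before it can locate the boundary.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{simplex method} minimizes a linear function over a polytope by walking along improving edges, and a \emph{pivot rule} selects the next edge. Much of its analysis uses only one property of a generic linear function: every face has exactly one local minimum. An injective function on the vertices of a simple polytope with this property is an \emph{abstract objective function} (AOF); see \cite{AS76,Kal88,WH88} and the survey of Kalai \cite{Kal97}. Directing every edge toward its smaller endpoint gives an \emph{acyclic unique sink orientation}.

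Two theorems from 1992 hold at this level of generality. On a $d$-polytope with $n$ facets, the argument of Kalai and Kleitman gives a monotone path of length $n^{O(\log d)}$ from every vertex to the optimum \cite{KK92,Kal97}. The rule \textsc{Random-Facet} of Kalai \cite{Kal92} and of Matou\v{s}ek, Sharir, and Welzl \cite{MSW96} finds a monotone path of expected length $2^{O(\sqrt{n\log n})}$; see also \cite{HZ15}. Thus short paths exist, but the paths that we know how to find are much longer. This paper asks whether a better rule can find paths of quasi-polynomial length.

We consider \emph{combinatorial pivot rules}. Such a rule knows the polytope. At every vertex that it visits, it is told which incident edges are improving, and it moves along one of them. The choice may depend on the whole history and on random bits, and there is no limit on time or memory. We even tell the rule the objective value of every vertex that it visits. The class contains \textsc{Random-Facet}, \textsc{Random-Edge}, Bland's rule, and the history-based rules of Zadeh and Cunningham.

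\paragraph{Previous bounds for abstract objective functions.}
Stretched-exponential and exponential lower bounds are known for individual rules, each on instances designed for that rule. They were proved for \textsc{Random-Facet} by Matou\v{s}ek \cite{Mat94} (see also \cite{Gar02}), for \textsc{Random-Edge} by Matou\v{s}ek and Szab\'o \cite{MS06} and by Hansen and Zwick \cite{HZ16}, and for several history-based rules by Thomas \cite{Tho17}.

The bounds that apply to \emph{all} rules come from the query model of Szab\'o and Welzl \cite{SW01}, in which an algorithm may inspect arbitrary vertices of a cube. Schurr and Szab\'o \cite{SS04} proved a deterministic lower bound of $\Omega(d^2/\log d)$, and Batziou, Fearnley, Hollender, and Savani \cite{BFHS26} extended it to randomized algorithms. Very recently, Balig\'acs, Disser, and Mosis \cite{BDM26} proved the first superpolynomial bound, $d^{\Omega(\log d)}$. To our knowledge, this is also the best lower bound for arbitrary combinatorial pivot rules on polytopes with polynomially many facets. It has the same form as the Kalai--Kleitman bound, so it leaves room for a quasi-polynomial rule. No lower bound on the length of shortest paths can exclude such a rule.

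\begin{table}[t]
\centering
\begin{tabular*}{\textwidth}{@{\extracolsep{\fill}}llll@{}}
\toprule
Work & Applies to & Polytope & Lower bound\\
\midrule
\cite{Mat94,Gar02} & \textsc{Random-Facet} & cube & $2^{\Omega(\sqrt d)}$\\
\cite{HZ16} & \textsc{Random-Edge} & cube & $2^{\Omega(\sqrt{d\log d})}$\\
\cite{BFHS26} & all query algorithms & cube & $\Omega(d^2/\log d)$\\
\cite{BDM26} & all query algorithms & cube & $d^{\Omega(\log d)}$\\
\addlinespace
\textbf{This work} & all combinatorial rules & $O(d^{6/5})$ facets & $2^{\Omega((d/\log d)^{1/5})}$\\
 & all combinatorial rules & at most $2d$ facets & $2^{\Omega((d/\log d)^{1/6})}$\\
\bottomrule
\end{tabular*}
\caption{Selected lower bounds for randomized algorithms on abstract objective functions in dimension $d$.}
\label{tab:results}
\end{table}

\subsection{Our result: no combinatorial pivot rule is quasi-polynomial}

\begin{theorem}
\label{thm:main}
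There is a constant $\alpha>0$ with the following property. For every sufficiently large $d$, there are a simple $d$-polytope with $O(d^{6/5})$ facets and a distribution of abstract objective functions on it such that every randomized combinatorial pivot rule, from every fixed starting vertex, makes at least
\[
 2^{\alpha(d/\log d)^{1/5}}
\]
pivots with probability $1-o(1)$. The same holds for a polytope with at most $2d$ facets, with $1/6$ in place of $1/5$.
\end{theorem}

The polytope is explicit, and the distribution does not depend on the rule. By averaging, every rule has a fixed AOF on which its expected number of pivots is stretched exponential. Together with the bound for \textsc{Random-Facet}, this shows that the best worst-case expected number of pivots of a combinatorial rule, over all AOFs on simple polytopes with at most $n$ facets, is $2^{n^{\Theta(1)}}$. The exponent lies between $1/6-o(1)$ and $1/2+o(1)$. Table~\ref{tab:results} places the theorem among the earlier bounds.

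\subsection{Related work and comments about the model}

\paragraph{What the theorem does not cover.}
Our polytopes are not cubes, and our objective functions need not be linear. The proof also uses that a pivot cannot be undone or tried out in advance. It therefore does not apply to algorithms that backtrack or jump, or to rules that see the objective values of unvisited neighbors. In particular, the query problem on cubes remains open: its best upper bound is $e^{\sqrt{(2+o(1))d}}$, due to Hansen and Zwick \cite{HZ26}, and we do not improve the lower bound of \cite{BDM26} for it.

\paragraph{Other models.}
G\"artner \cite{Gar95} proved an exponential lower bound for deterministic algorithms for abstract optimization problems, where an oracle supplies improvements and there is no polytope. For linear objective functions, Friedmann, Hansen, and Zwick \cite{FHZ11} proved subexponential lower bounds for \textsc{Random-Edge} and \textsc{Random-Facet}, and Disser, Loho, Maat, and Mosis \cite{DLMM25} proved lower bounds for classes of ranking-based rules.

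\section{Overview of the techniques}
\label{sec:overview}

This section is informal, and the proofs do not depend on it.

\subsection{Hidden restarts and two barriers}

A set of vertices is \emph{absorbing} if no improving edge leaves it. An absorbing face can be given a new objective function \cite{SS04}. If the new function is an independent copy of a hard instance, then a rule that enters the face has to start again. Matou\v{s}ek and Szab\'o \cite{MS06} used such restarts to double the running time of \textsc{Random-Edge} repeatedly.

Against an arbitrary rule, the face must be hidden. This is delicate, because every vertex outside an absorbing face needs an improving edge that points toward it. The solution of \cite{BFHS26,BDM26} is to modify the orientation only at vertices that lack a suitable edge. A vertex with many improving edges is likely to have one by chance, so the face stays invisible until the rule has optimized enough coordinates. To nest $L$ restarts in this way, we want thresholds $b_1<\dots<b_L$ such that the restart of level $k$ takes place before $b_k$ coordinates are optimized, while all higher levels remain invisible.

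\paragraph{Barrier 1: on a cube, half of the improving edges are useless.}
An improving edge of a cube points toward an independent random vertex with probability $\frac12$. The guaranteed number of useful edges therefore drops by a constant factor at each level (in \cite{BDM26}, by a factor of $8$), and only $O(\log d)$ levels fit. We need the loss per level to be a fraction $O(1/L)$ of the coordinates.

\paragraph{Barrier 2: the rule can refuse to enter.}
Once the rule knows which coordinates define the next region, it can leave a few of them untouched and optimize all others. This exposes the higher levels at once. The construction of \cite{BDM26} guards against this with many alternative regions, but every region that the rule refuses takes coordinates away from the next restart. We need a single region on few coordinates that the rule cannot avoid.

\subsection{Our construction}

We work on a product of $m$ copies of a simple polytope $P_q$. Every vertex of $P_q$ has a \emph{label}, which is a nonempty subset of $[q]$. For every symbol $u\in[q]$ there is a linear function on $P_q$ whose improving edges can add only $u$ to the label. Consequently, if $u\in S$, then the vertices with labels contained in $S$ form an absorbing set.

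The cube $\{0,1\}^q$ has all these properties except one: it has a vertex with the empty label, and that vertex lies in every such set. In $P_q$, a label that is not contained in $S$ is contained in $S\cup\{u\}$ for at most one symbol $u$. Hence a new random level loses only a fraction $1/q$ of the coordinates, and $q=\Theta(L)$ removes Barrier~1.

An instance of level $k$ chooses a random symbol $w_i$ for every coordinate and a small random set $D$ of coordinates, its \emph{mask}. Its \emph{gate} consists of the vertices at which sufficiently many coordinates $i\in D$ have label $\{w_i\}$. Outside the gate we place one instance of level $k-1$. Inside the gate we place another, on the coordinates outside $D$. When the rule has nearly solved the first instance, the improving edges turn toward $w$. They do so both inside and outside $D$, so the coordinates outside the mask serve as decoys. The gate then acts as a random sample that estimates how many coordinates the rule has optimized.

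\subsection{Replaying the approach to the gate}

The sample is accurate only if the rule does not know the mask, and the rule does learn something: on the way to the gate, the orientation changes up to $k$ times, at moments that depend on $D$. We show that these moments are all that it learns. Its path can be recomputed from randomness independent of $D$ and a \emph{record} of $k$ small integers. A union bound over the records shows that $D$ is a good sample for every set of coordinates that the rule can optimize, which removes Barrier~2. This way of bounding the information about a hidden mask, by a replay and a union bound over short records, is taken from Czumaj, Peng, and Wang \cite{CPW26}, who use it for a lower bound in property testing.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives the notation, two operations on AOFs, and the properties of $P_q$. Section~\ref{sec:dist} defines the hard distribution. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from two statements, which Sections~\ref{sec:valid} and~\ref{sec:walks} prove. Appendix~\ref{app:polytope} constructs $P_q$.

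\section{Preliminaries}
\label{sec:prelim}

\subsection{Model and notation}

Let $f$ be an injective function on the vertices of a simple polytope. A move from $x$ to an adjacent vertex $x'$ is \emph{improving} if $f(x')<f(x)$. The function is an AOF if every nonempty face has exactly one \emph{local minimum}, that is, one vertex with no improving move inside the face. A set of vertices is \emph{absorbing} for $f$ if no improving move leaves it. Products of simple polytopes are simple, and their faces are the products of faces.

\paragraph{Conventions.}
Our functions take values in the finite words over $\{0,\dots,N\}$, for some $N\ge2$, ordered lexicographically. Juxtaposition denotes concatenation. The map $a_1\cdots a_r\mapsto\sum_h(a_h+1)(N+2)^{-h}$ converts words into real numbers and preserves their order. Logarithms are natural. If $X$ is a sum of independent Bernoulli variables and $\mu,a>0$, then the Chernoff bounds state that
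\begin{equation}
\label{eq:chernoff}
 \Pr[X\ge\mu+a]\le e^{-a^2/(2\mu+a)}\ \text{ if }\mathbb EX\le\mu,
 \qquad
 \Pr[X\le\mu-a]\le e^{-a^2/(2\mu)}\ \text{ if }\mathbb EX\ge\mu.
\end{equation}

\subsection{Products and gluing}

The next two lemmas are versions of the product and hypersink constructions of Schurr and Szab\'o \cite{SS04}.

\begin{lemma}[Product]
\label{lem:product}
Let $g$ be an AOF on $P$ whose values are words of equal length, and let $f_y$ be an AOF on $Q$ for every vertex $y$ of $P$. Then $h(y,z)=g(y)f_y(z)$ is an AOF on $P\times Q$. Its improving moves at $(y,z)$ are those of $g$ at $y$ and those of $f_y$ at $z$.
\end{lemma}
\begin{proof}
Injectivity and the description of the moves are immediate. Hence $(y,z)$ is a local minimum of a face $\Phi\times\Psi$ exactly if $y$ is the local minimum of $g$ on $\Phi$ and $z$ is that of $f_y$ on $\Psi$.
\end{proof}

\begin{lemma}[Gluing]
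\label{lem:glue}
Let $f$ and $g$ be AOFs on the same polytope, and let $X$ be absorbing for both. Order $X$ by $g$, order its complement by $f$, and put $X$ below its complement. The result is an AOF. Its improving moves are those of $g$ at the vertices of $X$ and those of $f$ at all other vertices.
\end{lemma}
\begin{proof}
In all three orders, every edge with exactly one endpoint in $X$ is directed into $X$. This proves the statement about the moves. A face that misses $X$ is ordered by $f$. If a face meets $X$, then its local minima for $f$ and for $g$ both lie in $X$, since each can be reached from a vertex of $X$ by improving moves. So the only local minimum of the face in the new order is that of $g$.
\end{proof}

\subsection{A polytope with labeled vertices}

The following lemma, proved in Appendix~\ref{app:polytope}, contains all the geometry that we use.

\begin{lemma}[The factor]
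\label{lem:factor}
For every $q\ge2$ there is a simple $(q-1)$-polytope $P_q$ with at most $q(q-1)$ facets whose vertex set $V$ carries labels $\lambda(y)\subseteq[q]$ and AOFs $\rk_u:V\to\{1,\dots,|V|\}$, $u\in[q]$, such that:
\begin{enumerate}[label=(\roman*)]
\item every label is nonempty;
\item if $y\to y'$ is an improving move for $\rk_u$, then $\lambda(y')\subseteq\lambda(y)\cup\{u\}$;
\item the minimizer of $\rk_u$ has label $\{u\}$.
\end{enumerate}
\end{lemma}

\section{The hard input distribution}
\label{sec:dist}

\subsection{Parameters}

Let $L$ be a sufficiently large integer, and put
\begin{equation}
\label{eq:params}
 T=2^L,\qquad q=8L,\qquad s=\lceil600L^3\log L\rceil,\qquad m=qs.
\end{equation}
For $0\le k\le L$, let
\begin{equation}
\label{eq:thresholds}
 b_k=(4k+2)s,\qquad \theta_k=(4k+1)\frac sq.
\end{equation}
Note that $b_L<m$. The failure probabilities are expressed by
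\begin{equation}
\label{eq:delta}
 \gamma=\frac{s}{q(8L+4)},\qquad \delta=4T(m+2)^Le^{-\gamma}.
\end{equation}
We have $6L\log L\le\gamma\le s/3$, and $m+2\le L^5$ for large $L$. Therefore
\begin{equation}
\label{eq:small}
 2^{L+1}\delta\le8(4/L)^L\le2^{-L}.
\end{equation}
The polytope is $\Pi=P_q^m$, with vertices $x=(x_1,\dots,x_m)\in V^m$. For $J\subseteq[m]$, a \emph{$J$-fiber} is a face of $\Pi$ obtained by fixing the coordinates outside $J$.

\subsection{Centers and targets}

\paragraph{Centers.}
A \emph{center} on $J$ is a vector $c\in[q]^J$. We identify it with the set $\{(i,c_i):i\in J\}$ and write $c_D$ for its restriction to $D\subseteq J$. A \emph{$c$-move} replaces one coordinate $x_i$, $i\in J$, by an adjacent vertex of $P_q$ with smaller $\rk_{c_i}$. Let $\lin_c(x)$ be the word with letters $\rk_{c_i}(x_i)$, $i\in J$, in increasing order of $i$. By Lemma~\ref{lem:product}, $\lin_c$ is an AOF on every $J$-fiber, and its improving moves are the $c$-moves. Put
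\[
 \Lambda(x)=\{(i,a):i\in[m],\ a\in\lambda(x_i)\}.
\]
By Lemma~\ref{lem:factor}(ii), every $c$-move $x\to x'$ satisfies
\begin{equation}
\label{eq:move}
 \Lambda(x')\subseteq\Lambda(x)\cup c.
\end{equation}
For $U\subseteq[m]\times[q]$, the set of coordinates whose labels are covered by $U$ is
\[
 Z(x,U)=\{i\in[m]:(i,a)\in U\text{ for all }a\in\lambda(x_i)\}.
\]

\paragraph{Targets.}
A \emph{target} is a family $\cG$ of subsets of $[m]\times[q]$ that is closed under taking subsets; the empty family $\emptyset$ is allowed. We write $x\in\cG$ for $\Lambda(x)\in\cG$, and in this way we also regard a target as a set of vertices. For $U\subseteq[m]\times[q]$, let
\[
 \cG+U=\{A:A\setminus U\in\cG\}.
\]
This is a target that contains $\cG$. The operation is monotone in both arguments, distributes over unions of targets, and satisfies $(\cG+U)+U'=\cG+(U\cup U')$. We say that $\cG$ \emph{ignores} $U$ if $\cG+U=\cG$. Thus $\cG+U$ ignores every subset of $U$ and every set that $\cG$ ignores. By \eqref{eq:move},
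\begin{equation}
\label{eq:ignore}
 \text{if $\cG$ ignores a center $c$, then no $c$-move leaves $\cG$.}
\end{equation}

\subsection{The construction}

A \emph{seed} collects the random choices of an instance.

\begin{definition}[Random seeds]
\label{def:seed}
A random seed of level $0$ on $J\subseteq[m]$ consists of a uniform center $w$ on $J$. Its \emph{mask} is $D=J$, and its \emph{gate} $\cR$ is the family of all subsets of $[m]\times[q]$.

A random seed of level $k\ge1$ on $J$ is a tuple $I=(w,D,I_0,I_1)$. Here $w$ is a uniform center on $J$, the \emph{mask} $D$ contains every element of $J$ independently with probability $1/q$, and $I_0$ is a random seed of level $k-1$ on $J$. These three choices are independent. Given them, $I_1$ is a random seed of level $k-1$ on $J\setminus D$. The \emph{gate} $\cR$ of $I$ consists of the sets $A$ for which at least $\theta_k$ indices $i\in D$ occur in no pair $(i,a)\in A\setminus w$.
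\end{definition}

The gate is a target. It ignores $w$ and all pairs $(i,a)$ with $i\notin D$. For $k\ge1$ and every $U$,
\begin{equation}
\label{eq:gate}
 x\in\cR+U\quad\Longleftrightarrow\quad |Z(x,w\cup U)\cap D|\ge\theta_k.
\end{equation}

We define the objective function recursively. The recursion has two additional arguments: a target $\cG$ that is to become absorbing, and a center $v$ that determines the moves inside it. It returns the value of $x$, a center that describes the improving moves at $x$, and a set of pairs that is used only in the analysis.

\begin{definition}[Evaluation]
\label{def:eval}
Let $I$ be a seed of level $k$ on $J$ with center $w$, mask $D$, and gate $\cR$. Let $v$ be a center on $J$ and let $\cG$ be a target. Put
\[
 v'=v_{J\setminus D},\qquad \cY=\cG+w_D,\qquad \cX=\cR\cup(\cG+w),
\]
so that $\cG\subseteq\cY\subseteq\cX$. The triple $\Eval(I,v,\cG;x)$ is defined as follows.
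\begin{enumerate}[label=(E\arabic*)]
\item If $x\in\cY$, it is $\bigl(0\lin_v(x),\ v,\ \emptyset\bigr)$.
\item If $x\in\cR\setminus\cY$, it is $\bigl(1\lin_{w_D}(x)F',\ w_D\cup c',\ w_D\cup U'\bigr)$, where $(F',c',U')=\Eval(I_1,v',\cY;x)$. For $k=0$, all of $F',c',U'$ are empty.
\item If $x\in\cX\setminus(\cR\cup\cY)$, it is $\bigl(1\lin_{w_D}(x)\lin_{v'}(x),\ w_D\cup v',\ w_D\bigr)$.
\item If $x\notin\cX$, it is $\bigl(2F',\ c',\ w\cup U'\bigr)$, where $(F',c',U')=\Eval(I_0,w,\cX;x)$.
\end{enumerate}
The leading $0$, $1$, and $2$ are letters. For $k=0$, cases (E3) and (E4) do not occur.
\end{definition}

\subsection{Properties used in the analysis}

Part (iii) of the next lemma says when a vertex cannot notice that a target has been made absorbing. It plays the role of \cite[Lemma~6]{BDM26} and of the face surgery of \cite{BFHS26}. The third component of $\Eval$ corresponds to the certification of edges in \cite{BDM26}.

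\begin{lemma}[Locality]
\label{lem:local}
Let $(F,c,U)=\Eval(I,v,\cG;x)$ for a seed $I$ on $J$.
\begin{enumerate}[label=(\roman*)]
\item We have $U\subseteq J\times[q]$ and $c\subseteq U\cup v$.
\item If $x\notin\cG$, then $x\notin\cG+U$.
\item If $\cG^*\supseteq\cG$ is a target and $x\notin\cG^*+U$, then $\Eval(I,v,\cG^*;x)=(F,c,U)$.
\item If $\cG=\emptyset$, then the triple depends only on $I$ and $(x_i)_{i\in J}$, and $c\subseteq U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the level; at level $0$, the steps about the recursive call are omitted. Part (i) is immediate in each case.

(ii) In case (E1), $U$ is empty. In case (E3), $\cG+U=\cY$. In case (E2), induction gives $x\notin\cY+U'=\cG+U$. In case (E4), induction gives
\begin{equation}
\label{eq:left}
 x\notin\cX+U'=(\cR+U')\cup(\cG+U).
\end{equation}

(iii) Let $\cY^*\supseteq\cY$ and $\cX^*\supseteq\cX$ be defined from $\cG^*$. Case (E1) clearly persists. In cases (E2) and (E3), we have $w_D\subseteq U$, so $x\notin\cY^*$ and the same case applies to $\cG^*$. In case (E2), moreover, $x\notin\cY^*+U'$, so the recursive results agree by induction. In case (E4), the hypothesis and \eqref{eq:left} give $x\notin(\cR+U')\cup(\cG^*+U)=\cX^*+U'$. Hence (E4) applies to $\cG^*$, and induction again finishes the proof.

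(iv) If $\cG=\emptyset$, then $\cY=\emptyset$ and $\cX=\cR$, so only (E2) and (E4) occur. Case (E2) passes on the empty target. Case (E4) does not use $v$, and (i) gives $c'\subseteq U'\cup w=U$. Finally, every target formed in the recursion ignores all pairs $(i,a)$ with $i\notin J$.
\end{proof}

For the empty target we write
\[
 \Eval(I,v,\emptyset;x)=\bigl(f_I(x),c_I(x),U_I(x)\bigr).
\]
The \emph{hard distribution} is the law of $f_I$ for a random seed $I$ of level $L$ on $[m]$. The coordinates in $Z(x,U_I(x))$ are \emph{settled} at $x$ for $I$. The \emph{final region} $\cE(I)$ of a seed is its gate $\cR$ at level $0$, and is $\cR\cap\cE(I_1)$ at higher levels.

\section{Proof of the main theorem}
\label{sec:main}

\subsection{The two main statements}

The first statement shows that the construction produces AOFs.

\begin{theorem}[Validity]
\label{thm:valid}
Let $I$ be a seed on $J$, let $\cG$ be a target that ignores a center $v$ on $J$, and write $\Eval(I,v,\cG;x)=(F(x),c(x),U(x))$. On every $J$-fiber, $F$ is an AOF whose improving moves at $x$ are exactly the $c(x)$-moves. In particular, $\cG$ is absorbing for $F$ on the fiber.
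\end{theorem}

The second statement bounds the progress of a rule. A \emph{walker} is a deterministic procedure that starts at a fixed vertex of $\Pi$. At each vertex it receives an \emph{answer}, which consists of a word and a center $c$. It then stops or makes a $c$-move, as a function of its history. We require that it is defined for all sequences of answers and that it visits at most $T$ vertices. In its \emph{run} $x^1,x^2,\dots$ on a seed $I$, the answer at $x$ is $(f_I(x),c_I(x))$.

The \emph{finishing time} $\tau$ of the run is the first $t$ with $x^t\in\cE(I)$, or $\infty$ if there is none. A run on a seed of level $k$ is \emph{slow} if $\tau\ge2^k$ and every visited vertex $x^t$ with $t\le\tau$ has at most $b_k$ settled coordinates.

\begin{theorem}[Slow progress]
\label{thm:slow}
For every $0\le k\le L$, every $J\subseteq[m]$, and every walker, the run on a random seed of level $k$ on $J$ is slow with probability at least $1-(2^{k+1}-1)\delta$.
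\end{theorem}

\subsection{From walkers to pivot rules}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I$ be a random seed of level $L$ on $[m]$. By Theorem~\ref{thm:valid}, $f_I$ is an AOF on $\Pi$. Let $x$ be its minimizer and put $c=c_I(x)$. No $c$-move exists at $x$, so $\lambda(x_i)=\{c_i\}$ for every $i$ by Lemma~\ref{lem:factor}(iii). By Lemma~\ref{lem:local}(iv), all $m$ coordinates are settled at $x$.

Let $\Delta$ be a simplex, and number its vertices by an arbitrary injection $g$ into the positive integers. By Lemma~\ref{lem:product}, $g(y)f_I(x)$ is an AOF on $\Delta\times\Pi$. Consider a combinatorial pivot rule on this polytope, and fix its starting vertex and its random bits. A walker can simulate the rule. It carries out the moves in $\Delta$ internally, and it computes the values and the improving edges from its answers, which is possible by Theorem~\ref{thm:valid}. It stops when it has visited $T$ vertices of $\Pi$, when the rule reaches the optimum, or when the answers are consistent with no seed.

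By Theorem~\ref{thm:slow} and \eqref{eq:small}, the run is slow with probability at least $1-2^{-L}$. In that case $\tau\ge T$, so every vertex of the run has at most $b_L<m$ settled coordinates, and none of them minimizes $f_I$. The run therefore has $T$ vertices, and the rule makes at least $T=2^L$ pivots. Averaging over the random bits gives the same conclusion for randomized rules.

It remains to choose $L$ and $\Delta$. The dimension of $\Pi$ is $d_L=m(q-1)=\Theta(L^5\log L)$, and $\Pi$ has at most $qd_L$ facets. Given $d$, take the largest $L$ with $d_L<d$, and let $\Delta$ have dimension $d-d_L$. Then $L=\Theta((d/\log d)^{1/5})$, and $\Delta\times\Pi$ has at most $qd_L+d=O(d^{6/5})$ facets. If we instead take the largest $L$ with $qd_L\le d$, then $L=\Theta((d/\log d)^{1/6})$, and there are at most $2d$ facets.
\end{proof}

\section{Unique local minima in all faces}
\label{sec:valid}

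\begin{proof}[Proof of Theorem~\ref{thm:valid}]
The last assertion follows from the others and \eqref{eq:ignore}, since $c(x)=v$ on $\cG$. We prove the others by induction on the level $k$. Fix a $J$-fiber, and use the notation of Definition~\ref{def:eval}. Observe that $\cY$ ignores $v$ and $w_D$, that $\cG+w$ ignores $v$ and $w$, and that $\cX$ ignores $w$. We obtain $F$ by one product and two gluings.

\emph{The product.} Let $F_1(x)$ be the word of $\Eval(I_1,v',\cY;x)$, or the empty word if $k=0$. On the whole fiber, define
\[
 H(x)=
 \begin{cases}
 \lin_{w_D}(x)\,F_1(x)&\text{if }x\in\cR,\\
 \lin_{w_D}(x)\,\lin_{v'}(x)&\text{if }x\notin\cR.
 \end{cases}
\]
Membership in $\cR$ depends only on the coordinates in $D$. On every $(J\setminus D)$-fiber, both $F_1$ and $\lin_{v'}$ are AOFs for which $\cY$ is absorbing, by induction and by \eqref{eq:ignore}, respectively. By Lemma~\ref{lem:product}, $H$ is an AOF. Its improving moves are the $w_D$-moves and the improving moves of its second part. Since $\cY$ ignores $w_D$, it is absorbing for $H$.

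The target $\cX$ is also absorbing for $H$. An improving move from a vertex of $\cR$ is a $w_D$-move or changes a coordinate outside $D$, so it stays in $\cR$. An improving move from a vertex of $(\cG+w)\setminus\cR$ is a $w_D$-move or a $v'$-move, so it stays in $\cG+w$.

\emph{The first gluing.} The target $\cY$ is absorbing for $H$ and for $\lin_v$. Lemma~\ref{lem:glue} gives an AOF $H'$ that orders $\cY$ by $\lin_v$, followed by the other vertices in the order of $H$. Since $\cY\subseteq\cX$, the target $\cX$ is absorbing for $H'$. By (E1)--(E3), $F$ and $H'$ order $\cX$ in the same way, and the improving moves of $H'$ at $x\in\cX$ are the $c(x)$-moves. If $k=0$, then $\cX$ contains the whole fiber, and we are done.

\emph{The second gluing.} Let $k\ge1$, and let $F_0(x)$ be the word of $\Eval(I_0,w,\cX;x)$. Since $\cX$ ignores $w$, induction shows that $F_0$ is an AOF for which $\cX$ is absorbing. The function $F$ orders $\cX$ by $H'$, followed by the other vertices in the order of $F_0$. By Lemma~\ref{lem:glue}, it is an AOF with the stated improving moves.
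\end{proof}

\section{Adaptive walks}
\label{sec:walks}

We prove Theorem~\ref{thm:slow} by induction on $k$. For $k=0$, the finishing time is $1$. The starting vertex $x$ is fixed, and a coordinate $i\in J$ is settled there only if $\lambda(x_i)=\{w_i\}$, because labels are nonempty. These events are independent, and each has probability at most $1/q$. Since $m/q=s$, the bound \eqref{eq:chernoff} shows that more than $b_0=2s$ coordinates are settled with probability at most $e^{-s/3}\le\delta$.

Now let $k\ge1$, fix a walker $\cA$, and let $I=(w,D,I_0,I_1)$ be a random seed of level $k$ on $J$ with gate $\cR$. Write $\varepsilon=(2^k-1)\delta$ for the failure bound at level $k-1$. We divide the run into three phases: the walk through $I_0$, the approach to the gate, and the walk through $I_1$.

\subsection{The walk through the first instance}

Let $\cA_0$ be the walker that prepends the letter $2$ to every word and otherwise acts as $\cA$. We call its run on $I_0$ the \emph{reference run}, and we denote its finishing time by $\sigma$. The reference run depends only on $I_0$. For a vertex $x$ of this run, put
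\[
 Z(x)=Z\bigl(x,\,w\cup U_{I_0}(x)\bigr).
\]

\begin{lemma}[The gate is invisible]
\label{lem:first}
Except with probability $\varepsilon+2Te^{-\gamma}$, the reference run is slow, and each of its vertices $x$ up to time $\sigma$ satisfies
\begin{equation}
\label{eq:first}
 |Z(x)|\le4ks\qquad\text{and}\qquad|Z(x)\cap D|<\theta_k.
\end{equation}
In that case, the run of $\cA$ on $I$ visits the same vertices up to time $\sigma$. They lie outside $\cR$ and have at most $b_k$ settled coordinates for $I$.
\end{lemma}
\begin{proof}
By induction, the reference run is slow except with probability $\varepsilon$. Condition on a seed $I_0$ for which it is slow, and fix one of its vertices $x$ up to time $\sigma$. At most $b_{k-1}=(4k-2)s$ coordinates are settled at $x$ for $I_0$. Every other $i\in J$ has a symbol $a\in\lambda(x_i)$ with $(i,a)\notin U_{I_0}(x)$, and it belongs to $Z(x)$ only if $w_i=a$. By \eqref{eq:chernoff}, this happens for more than $2s$ coordinates with probability at most $e^{-s/3}\le e^{-\gamma}$.

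Next, condition on a center $w$ with $|Z(x)|\le4ks$. The mask is independent of $I_0$ and $w$. So \eqref{eq:chernoff}, with $\mu=4ks/q$ and $a=s/q$, gives
\[
 \Pr\bigl[|Z(x)\cap D|\ge\theta_k\bigr]\le\exp\Bigl(-\frac{s}{q(8k+1)}\Bigr)\le e^{-\gamma}.
\]
A union bound over at most $T$ vertices proves the first assertion.

By \eqref{eq:gate}, a vertex that satisfies \eqref{eq:first} lies outside $\cR+U_{I_0}(x)$. Its evaluation for $I$ therefore uses (E4) and calls $\Eval(I_0,w,\cR;x)$. By Lemma~\ref{lem:local}(iii), this equals $\Eval(I_0,w,\emptyset;x)$. Hence the answer at $x$ is $(2f_{I_0}(x),c_{I_0}(x))$, and the settled set is $Z(x)$. Induction on time shows that the two runs agree.
\end{proof}

\subsection{The approach to the gate}

Starting from $K_1=I_0$, let $K_{j+1}$ be the second subseed of $K_j$, so that $K_k$ has level $0$. Let $\cB_j$ be the gate of $K_j$, and let $z^j$ be the restriction of its center to its mask. The masks of $K_1,\dots,K_k$ partition $J$, and $\cE(I_0)=\cB_1\cap\dots\cap\cB_k$. For $0\le j\le k$, put
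\[
 U_j=w\cup z^1\cup\dots\cup z^j,\qquad Z_j(x)=Z(x,U_j),\qquad \cR_j=\cR+U_j,
\]
and let $\cR_{k+1}$ be the family of all sets. Then $\cR=\cR_0\subseteq\cR_1\subseteq\dots\subseteq\cR_{k+1}$. By \eqref{eq:gate}, for $j\le k$,
\begin{equation}
\label{eq:zone-test}
 x\in\cR_j\quad\Longleftrightarrow\quad|Z_j(x)\cap D|\ge\theta_k.
\end{equation}
For $0\le j\le k$, \emph{zone $j$} consists of the vertices in $\cB_1\cap\dots\cap\cB_j\cap(\cR_{j+1}\setminus\cR_j)$.

\begin{lemma}[Zones]
\label{lem:zones}
Let $x$ lie in zone $j$.
\begin{enumerate}[label=(\roman*)]
\item The settled set at $x$ is $Z_j(x)$. The answer at $x$ is given by a formula in $j$, $x$, $I_0$, and $w$ alone, which we call the \emph{zone-$j$ answer}.
\item If $x\to x'$ is a $c_I(x)$-move, then $Z_j(x)\subseteq Z_j(x')$, and $x'$ lies in $\cR$ or in a zone $j'\le j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $x\notin\cR$, the evaluation uses (E4) at $I$ and calls $K_1$ with target $\cR_0$. For $h\le j$, we have $x\in\cB_h\setminus\cR_h$. So the call to $K_h$, whose target is $\cR_{h-1}$, uses (E2) with $\cY=\cR_h$. If $j<k$, then the call to $K_{j+1}$ uses (E1), because $x\in\cR_{j+1}$. Let $w'$ be the restriction of $w$ to the coordinates outside the masks of $K_1,\dots,K_j$. We obtain
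\[
 f_I(x)=2\;1\lin_{z^1}(x)\;\cdots\;1\lin_{z^j}(x)\;0\lin_{w'}(x),
 \qquad c_I(x)=z^1\cup\dots\cup z^j\cup w',
\]
where the final block $0\lin_{w'}(x)$ is absent if $j=k$. Also $U_I(x)=U_j$. This proves (i).

Since $c_I(x)\subseteq U_j$, the inclusion \eqref{eq:move} gives $Z_j(x)\subseteq Z_j(x')$. Each of $\cB_1,\dots,\cB_j,\cR_{j+1}$ ignores $c_I(x)$, so $x'$ lies in all of them. If $x'\notin\cR$, then $x'$ lies in zone $j'$, where $j'\le j$ is the largest index with $x'\notin\cR_{j'}$.
\end{proof}

Suppose that the event of Lemma~\ref{lem:first} holds and that $\sigma<\infty$. Since $x^\sigma\in\cE(I_0)$, we have $U_{I_0}(x^\sigma)=z^1\cup\dots\cup z^k$. Thus \eqref{eq:first} places $x^\sigma$ in zone $k$. The \emph{approach} is the part of the run on $I$ from time $\sigma$ on that precedes the first vertex in $\cR$; it may last until the walker stops. By Lemma~\ref{lem:zones}, every vertex of the approach lies in a zone, and the zone number never increases.

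\paragraph{Records and replays.}
A \emph{record} is a vector $r\in\{0,\dots,m+1\}^k$. Whenever $\sigma<\infty$, its \emph{replay} is the following execution of $\cA$. It copies the reference run up to time $\sigma$ and sets a counter $j$ to $k$. On arriving at each further vertex $x$, it does two things.
\begin{enumerate}
\item While $j\ge1$ and $|Z_j(x)|\ge r_j$, it decreases $j$ by one.
\item It gives $\cA$ the zone-$j$ answer at $x$.
\end{enumerate}
A replay is determined by $I_0$, $w$, and $r$. In particular, it does not depend on $D$.

\begin{lemma}[Exact replay]
\label{lem:replay}
If the event of Lemma~\ref{lem:first} holds and $\sigma<\infty$, then the replay of some record visits the vertices of the approach, with its counter equal to the zone number at each of them.
\end{lemma}
\begin{proof}
For $1\le h\le k$, let $t_h$ be the first time in the approach at which the zone number is less than $h$, and put $r_h=|Z_h(x^{t_h})|$. If there is no such time, put $r_h=m+1$.

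The claim holds at time $\sigma$. Suppose that it holds up to time $t-1$, when the zone number is $j$, and that $x^t$ belongs to the approach and lies in zone $j'\le j$. The walker has received the same answers in both executions, so the replay also moves to $x^t$. For $j'<h\le j$ we have $t_h=t$, so the counter falls to $j'$.

It remains to show that it falls no further. This is clear if $j'=0$ or if $t_{j'}$ does not exist. Otherwise, all moves between the times $t$ and $t_{j'}$ start in zone $j'$, and Lemma~\ref{lem:zones}(ii) gives $Z_{j'}(x^t)\subseteq Z_{j'}(x^{t_{j'}})$. By \eqref{eq:zone-test}, the inclusion is strict, since only the second vertex lies in $\cR_{j'}$. Hence $|Z_{j'}(x^t)|<r_{j'}$.
\end{proof}

\begin{lemma}[The gate cannot be avoided]
\label{lem:approach}
With probability at most $T(m+2)^ke^{-\gamma}$, the event of Lemma~\ref{lem:first} holds, $\sigma<\infty$, and some vertex of the approach has more than $b_k$ settled coordinates.
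\end{lemma}
\begin{proof}
Condition on $I_0$ and $w$ only, and assume that $\sigma<\infty$. Collect the sets $Z_j(x)$, where $x$ is a vertex of some replay from time $\sigma$ on and $j$ is the counter at $x$. This is a fixed collection of at most $T(m+2)^k$ subsets of $J$, and $D$ still has its original distribution. For a member $Z$ with $|Z|>b_k$, the bound \eqref{eq:chernoff}, with $\mu=(4k+2)s/q$ and $a=s/q$, gives
\[
 \Pr\bigl[|Z\cap D|<\theta_k\bigr]\le\exp\Bigl(-\frac{s}{q(8k+4)}\Bigr)\le e^{-\gamma}.
\]
By Lemmas~\ref{lem:zones} and~\ref{lem:replay}, the settled set of every vertex of the approach belongs to the collection. By \eqref{eq:zone-test}, it has fewer than $\theta_k$ elements in $D$. A union bound completes the proof.
\end{proof}

\subsection{The walk through the second instance}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:slow}]
By \eqref{eq:chernoff}, we have $|D|\le2s$ except with probability $e^{-s/3}\le e^{-\gamma}$. Condition on arbitrary values of $I_0$, $w$, and $D$. The answers outside $\cR$ do not depend on $I_1$. So the conditioning determines whether the run enters $\cR$, and if it does, at which time and vertex.

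Suppose that it enters. At every $x\in\cR$, case (E2) gives
\[
 f_I(x)=1\lin_{w_D}(x)f_{I_1}(x),\qquad
 c_I(x)=w_D\cup c_{I_1}(x),\qquad
 U_I(x)=w_D\cup U_{I_1}(x),
\]
and so the run never leaves $\cR$. Define a walker $\cA_1$ that starts at the entry vertex and continues the simulation of $\cA$. It performs the moves in $J\setminus D$ and keeps track of the moves in $D$ internally. By Lemma~\ref{lem:local}(iv), the latter do not affect the answers of $I_1$, so $\cA_1$ can supply all answers that $\cA$ needs. Under the conditioning, $\cA_1$ is fixed and $I_1$ is a random seed of level $k-1$ on $J\setminus D$. By induction, the run of $\cA_1$ is slow except with probability $\varepsilon$.

Assume now that none of the failures above occurs, including those of Lemmas~\ref{lem:first} and~\ref{lem:approach}. By these two lemmas, every vertex visited outside $\cR$ has at most $b_k$ settled coordinates. If the run never enters $\cR$, then $\tau=\infty$ and the run is slow. This includes the case $\sigma=\infty$.

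Otherwise, the run visits at least $\sigma\ge2^{k-1}$ vertices before it enters $\cR$. Since $\cE(I)=\cR\cap\cE(I_1)$ and the run of $\cA_1$ is slow, we get $\tau\ge2^{k-1}+2^{k-1}=2^k$. Every vertex visited in $\cR$ up to time $\tau$ has at most $|D|+b_{k-1}\le b_k$ settled coordinates. So the run is slow in this case too.

The total failure probability is at most
\[
 2\varepsilon+\bigl(2T+T(m+2)^k+1\bigr)e^{-\gamma}\le2\varepsilon+\delta=(2^{k+1}-1)\delta.\qedhere
\]
\end{proof}

\section{Concluding remarks and open problems}

We have shown that no combinatorial pivot rule finds the quasi-polynomial paths that every abstract objective function admits. The stretched-exponential form of the bound for \textsc{Random-Facet} is thus unavoidable for this class of rules. The proof combines a polytope on which a new hidden level costs only a small fraction of the coordinates with a gate that a rule cannot locate without entering it.

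The exponent remains to be determined; in terms of the number of facets, it lies between $1/6$ and $1/2$. It is also open whether Theorem~\ref{thm:main} holds on cubes, and whether it extends to algorithms that inspect a vertex without moving to it. The first extension requires a substitute for Lemma~\ref{lem:factor}(i). The second requires a substitute for Lemma~\ref{lem:replay}, whose records are short because the zone number never increases. Achieving both would give a stretched-exponential lower bound in the query model of Szab\'o and Welzl.

\appendix

\section{The labeled polytope: proofs}
\label{app:polytope}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
For distinct $a,b\in[q]$, let $\eta_{ab}=2^{-(qa+b)}$. These are distinct powers of two, and their sum is less than $1$. Define
\[
 P_q=\Bigl\{y\in\mathbb R^q:\ \sum_ay_a=0,\quad y_a-y_b\le1+\eta_{ab}\ \text{ for all }a\ne b\Bigr\}.
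\]
This polytope has dimension $q-1$ and at most $q(q-1)$ facets. (It is a polytrope in the terminology of Joswig and Kulas \cite{JK10}.) For $y\in P_q$, let $G(y)$ be the directed graph on $[q]$ with an arc $(a,b)$ for every tight inequality.

\emph{Vertices and labels.} The underlying undirected multigraph of $G(y)$ has no cycle. Otherwise, summing the tight equations around the cycle would show that a signed sum of distinct numbers $\eta_{ab}$ is an integer, whereas such a sum is nonzero and has absolute value less than $1$. At a vertex, the tight equations determine $y$, so $G(y)$ is connected and hence a spanning tree. Thus exactly $q-1$ inequalities are tight at every vertex, and $P_q$ is simple.

No index is both the head of an arc $(a,b)$ and the tail of an arc $(b,c)$, since this would give $y_a-y_c>2$. For a vertex $y$, let $\lambda(y)$ be the set of tails of $G(y)$. Its complement is the set of heads. The tree has an arc, which proves (i).

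\emph{Edges and rankings.} Let $y,y'$ be adjacent vertices. Their trees share $q-2$ arcs, which form a forest $\Gamma$ with two components. The vector $y'-y$ is nonzero, has sum zero, and is constant on each component. It is therefore positive on one component $S$ and negative on the other. In particular, every coordinate changes along every edge.

Let $\rk_u$ number the vertices in order of decreasing $y_u$, with ties broken arbitrarily. Its improving moves are exactly the moves that increase $y_u$. On each face, the linear function $y_u$ has a unique maximizer, and every other vertex has an edge in the face along which it increases. So $\rk_u$ is an AOF.

\emph{Labels along improving moves.} Suppose that $y\to y'$ is improving for $\rk_u$, so that $u\in S$. Let $b\in\lambda(y')\setminus\lambda(y)$. Then $b$ is not a tail in $G(y)$ and not a head in $G(y')$, so it is isolated in $\Gamma$. If $b\ne u$, it follows that $S=[q]\setminus\{b\}$. But $b$ is the head of some arc $(a,b)$ of $G(y)$, and then
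\[
 y'_a-y'_b>y_a-y_b=1+\eta_{ab},
\]
which is impossible. Hence $b=u$, which proves (ii).

\emph{The minimizer.} The point with coordinate sum zero and $y_u-y_b=1+\eta_{ub}$ for all $b\ne u$ satisfies all other inequalities strictly. It is therefore a vertex with label $\{u\}$. Improving moves for $\rk_u$ lead from it to the minimizer, and by (i) and (ii) they preserve this label. This proves (iii).
\end{proof}

\end{document}
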